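\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\length}{\operatorname{length}}

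\title[The $u$-invariant of finitely generated fields]{Systems of quadratic
forms and the $u$-invariant of finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that finitely generated fields have finite $u$-invariant. More
precisely, over a field of transcendence degree $m$ over a totally imaginary
number field, every quadratic form of dimension greater than $2^{m+7}$ is
isotropic. This follows from a linear bound for arbitrary systems of quadratic
forms: over a totally imaginary number field, $r$ forms in more than $128r$
variables have a common non-trivial zero in an extension of odd degree. As
applications, we obtain a uniform period-index bound for $2$-primary Brauer
classes, and we identify the homology of every orthogonal group of large
dimension over such a field with that of the Grothendieck-Witt space.
\end{abstract}

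\maketitle

\tableofcontents

\section*{Introduction}

By a theorem of Hasse, quadratic forms in five variables over a totally
imaginary number field are isotropic. By the theory of Tsen and Lang
\cite{Lan52}, the same holds for forms in more than $2^{m+1}$ variables over a
field of transcendence degree $m$ over a finite field. In other words, these
fields have finite $u$-invariant, where the $u$-invariant $u(K)$ of a non-real
field $K$ is the supremum of the dimensions of its anisotropic forms. It is a
long-standing question whether $u(K)$ is finite for the remaining finitely
generated non-real fields, such as $\Q(\sqrt{-1})(x,y)$; see for instance
\cite{LPS14}.

The question marks a limit of what hermitian $K$-theory says about individual
forms. Schlichting's localization theorem \cite[Theorem 9.19]{Sch17} reduces
the coherent Grothendieck-Witt groups of an arithmetic scheme to those of its
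residue fields, which are finitely generated. In negative degrees these are
Witt groups \cite[Proposition 6.3]{Sch17}. In positive degrees they are the
homotopy groups of a space with the homology of the orthogonal group of an
infinite sum of hyperbolic planes \cite[Corollary A.2]{Sch17}. Both
descriptions disregard hyperbolic planes. The $u$-invariant measures how large
a form can be without containing one.

In this article, we answer the question. We show in Theorem \ref{thm:u} that
$$u(K)\leq 2^{m+7}$$
for every field $K$ of transcendence degree $m$ over a totally imaginary number
field. It follows that all finitely generated fields have finite $u$-invariant
(Corollary \ref{cor:fg}). The theorem is a consequence of Theorem
\ref{thm:systems}, which says that $r$ quadratic forms in more than $128r$
variables over a totally imaginary number field have a non-trivial common zero
in an extension of odd degree. No assumption is made on the forms. As
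applications we obtain a period-index bound for $2$-primary Brauer classes that
depends only on the transcendence degree (Corollary \ref{cor:perind}), and a
range, independent of the form $q$, in which the homology of $O(q)$ is that of
the Grothendieck-Witt space of $K$ (Corollary \ref{cor:GW}).

Earlier results concern curves and local fields. For function fields of curves
over totally imaginary number fields, Lieblich, Parimala and Suresh
\cite{LPS14} deduced finiteness from a conjecture of Colliot-Th\'el\`ene on
zero-cycles, and Suresh \cite{Sur20} proved that the $u$-invariant is $8$. To
our knowledge, no bound was known in transcendence degree $m\geq 2$. For
$p$-adic function fields, the value $2^{m+2}$ was obtained by Parimala and
Suresh \cite{PS10} for non-dyadic curves and by Leep \cite{Lee13} in general.
The deduction of Theorem \ref{thm:u} from Theorem \ref{thm:systems} is Leep's
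argument; his input was a theorem of Heath-Brown \cite{HB10} on systems over
$p$-adic fields. That argument needs a number of variables which is
\emph{linear} in $r$. Over number fields, the known bounds for arbitrary systems
are quadratic in $r$ \cite{Lee84}, as is the bound in Birch's theorem
\cite{Bir62}. Rydin Myerson \cite{RM18} proved a Hasse principle with a linear
bound for systems in which every non-zero form of the pencil has large rank
compared with $r$. The systems that arise from function fields are not of this
kind: their pencils contain forms whose rank stays bounded as $r$ grows.
\vspace{1ex}

The article is organized as follows.
In Section \ref{sec:stable}, we restrict an arbitrary system in many variables
to a subspace on which it is \emph{stable}. The pencil of a stable system may
contain forms of small rank, but the forms of rank at most $\rho$ make up a
variety whose dimension is a small fraction of $\rho$. We call such a system
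\emph{thin}. Passing to a subspace in order to remove degeneracies goes back to
Schmidt \cite{Schm85}. Our use of Kempf's theorem is borrowed from Derksen
\cite{Der22}, and the tangent space argument in Proposition \ref{prop:thin} is
familiar from work on the rank of trilinear forms \cite{CM22}.

In Section \ref{sec:local}, we show that stable systems have non-singular zeros
over $p$-adic fields with large residue field. The method, minimization of a
lattice followed by a point count, is that of \cite{BLM62} and \cite{HB10}.

Section \ref{sec:level} contains the main new estimate, Proposition
\ref{prop:level}. It bounds the measure of the set on which the exponential sum
of a thin system can be large. As in \cite{BG99} and \cite{RM18}, the starting
point is that two points of this set repel each other. Here they do so only in
the directions of large rank. We therefore cover the set one scale at a time,
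and at each scale we pay for the dimension of one rank locus.

In Section \ref{sec:Hasse}, we deduce the Hasse principle for thin systems by
the circle method, and in Section \ref{sec:u} we prove the results stated above.
\vspace{1ex}

{\bf What is not proved.}
For finitely generated $K$ as in Theorem \ref{thm:u}, the expected value of
$u(K)$ is $2^{m+2}$, and this is a lower bound. Our upper bound exceeds it by the
factor $32$. We also do not know whether the extension of odd degree in Theorem
\ref{thm:systems} can be avoided.

\section{Stable quadratic maps}
\label{sec:stable}

This section is linear algebra over a field $F$ of any characteristic.

\subsection{Quadratic maps}
Let $V$ and $W$ be $F$-vector spaces of finite dimensions $n$ and $r$. A
\emph{quadratic map} $Q:V\to W$ is an element of $\Sym^2(V^*)\otimes W$. After
a choice of bases, it is a system of $r$ quadratic forms in $n$ variables. For
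$\lambda\in W^*$, we write $Q_\lambda=\lambda\circ Q$, and we denote its polar
form by
$$A_\lambda(x,y)=Q_\lambda(x+y)-Q_\lambda(x)-Q_\lambda(y).$$
A zero $x$ of $Q$ is \emph{non-singular} if the differential of $Q$ at $x$ is
surjective, that is, if $x$ is not in the radical of $A_\lambda$ for any
$\lambda\neq 0$.

\begin{definition}
Let $c>0$. The quadratic map $Q$ is called \emph{$c$-stable} if
$$\codim U\geq c\dim\Lambda$$
for all subspaces $U\subset V$ and $\Lambda\subset W^*$ such that
$Q_\lambda|_U=0$ for all $\lambda\in\Lambda$.
\end{definition}

\begin{lemma}
\label{lem:regularize}
Assume $\dim V>c\dim W$. Then there are subspaces $0\neq V'\subset V$ and
$W'\subset W$ such that $Q$ restricts to a $c$-stable map $V'\to W'$.
\end{lemma}

\begin{proof}
For $U\subset V$, let $W_U$ be the span of $Q(U)$. Choose $V'$ such that
$\dim V'-c\dim W_{V'}$ is maximal, and put $W'=W_{V'}$. The maximum is positive,
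so $V'\neq 0$. If $U\subset V'$ and if $\Lambda\subset W'^*$ vanishes on $Q(U)$,
then maximality gives
$\dim V'-\dim U\geq c(\dim W'-\dim W_U)\geq c\dim \Lambda$.
\end{proof}

\subsection{Extension of scalars}
Given bases $e_1,\dots,e_n$ of $V$ and $f_1,\dots,f_r$ of $W^*$, write
$Q_{f_j}=\sum_{i\leq l}c_{jil}\,x_ix_l$. Real numbers $a_1,\dots,a_r$ and
$b_1,\dots,b_n$ are called \emph{admissible weights} for these bases if all
$b_i$ are non-negative and
$$b_i+b_l\geq a_j\quad\text{whenever }c_{jil}\neq 0.$$

\begin{lemma}
\label{lem:weights}
If $Q$ is $c$-stable, then $2\sum b_i\geq c\sum a_j$ for all admissible weights.
\end{lemma}

\begin{proof}
For $t>0$, the forms $Q_{f_j}$ with $a_j>2t$ vanish on the span of the $e_i$
with $b_i\leq t$. Hence $\#\{i: b_i>t\}\geq c\,\#\{j: a_j>2t\}$. Now integrate
over $t\in(0,\infty)$.
\end{proof}

We will use the following theorem of Kempf \cite[Theorem 4.2 and Corollary
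4.3]{Kem78}. Let $G$ be a connected reductive group over a perfect field $F$,
acting on an affine $F$-variety $X$. Let $S\subset X$ be a $G$-stable closed
$F$-subvariety, and let $x\in X(F)$. If the closure of the orbit of $x$ meets
$S$, then there is a one-parameter subgroup $\mu$ of $G$, defined over $F$, such
that $\lim_{t\to 0}\mu(t)x$ exists and lies in $S$.

\begin{proposition}
\label{prop:basechange}
Let $F$ be perfect, and let $c$ be a positive integer. If $Q$ is $2c$-stable,
then $Q$ is $c$-stable over every field extension of $F$.
\end{proposition}

\begin{proof}
The pairs $(U,\Lambda)$ of given dimensions with $Q_\lambda|_U=0$ for all
$\lambda\in\Lambda$ form a closed subscheme of a product of Grassmannians. So it
suffices to treat the algebraic closure $\bar F$. Let $G=GL(V)\times GL(W)$ act
on $X=(\Sym^2(V^*)\otimes W)\times\End(V)\times\mathbb{A}^1$ by
$$(g,h)\cdot(P,\varphi,z)=
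(h\circ P\circ g^{-1},\ \varphi\circ g^{-1},\ \det(g)\det(h)^{-c}z).$$
Put $x=(Q,1,1)$ and $S=\{z=0\}$. A one-parameter subgroup $(g(t),h(t))$ is
diagonal in suitable bases over its field of definition, say
$g(t)^{-1}e_i=t^{b_i}e_i$ and $f_j\circ h(t)=t^{-a_j}f_j$. It multiplies
$c_{jil}$ by $t^{b_i+b_l-a_j}$ and $z$ by $t^{c\sum a_j-\sum b_i}$. Thus, the
limit of $x$ exists and lies in $S$ if and only if the weights are admissible
and $c\sum a_j>\sum b_i$.

Suppose that a pair $(U,\Lambda)$ violates $c$-stability over $\bar F$. Choose
bases that contain bases of $U$ and $\Lambda$. Put $b_i=0$ if $e_i\in U$ and
$b_i=1$ otherwise, and put $a_j=1$ if $f_j\in \Lambda$ and $a_j=0$ otherwise.
These weights are admissible, and $c\sum a_j>\sum b_i$. By Kempf's theorem,
there are weights with the same two properties for bases defined over $F$. This
contradicts Lemma \ref{lem:weights}.
\end{proof}

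\subsection{Rank loci}

\begin{definition}
Let $\kappa>0$. The quadratic map $Q$ is called \emph{$\kappa$-thin} if for all
integers $\rho\geq 0$ we have
$$\dim\{\lambda\in W^*\otimes_F\bar F:\ \rk A_\lambda\leq\rho\}\leq\kappa\rho.$$
\end{definition}

The case $\rho=0$ says that the linear map $\lambda\mapsto A_\lambda$ is
injective.

\begin{proposition}
\label{prop:thin}
If $Q$ is $c$-stable over $\bar F$ with $c>1$, then $Q$ is
$\frac{1}{c-1}$-thin.
\end{proposition}

\begin{proof}
We can assume $F=\bar F$. Let $Z$ be a reduced irreducible component of the locus
$\rk A_\lambda\leq \rho$. Let $\lambda_0\in Z$ be a point at which the rank takes
its maximum $\rho_0$ on $Z$. Let $U$ be the radical of $A_{\lambda_0}$, and let
$\Lambda\subset W^*$ be the Zariski tangent space of $Z$ at $\lambda_0$. For
$\mu\in\Lambda$, the minors of size $\rho_0+1$ of $A_{\lambda_0}+\epsilon A_\mu$
vanish over $F[\epsilon]/\epsilon^2$. The form $A_{\lambda_0}$ is non-degenerate
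on a complement of $U$, and the minors bordering this block show that $A_\mu$
vanishes on $U\times U$. So, $Q_\mu|_U$ is zero or, in characteristic $2$, the
square of a linear form. Letting $\mu$ run through a basis of $\Lambda$, we find
a subspace of codimension at most $\rho_0+\dim\Lambda$ in $V$ on which all
$Q_\mu$ vanish. Hence $\rho+\dim\Lambda\geq c\dim\Lambda$. Since
$\dim Z\leq\dim\Lambda$, we are done.
\end{proof}

\section{Zeros over local fields}
\label{sec:local}

Throughout this section, we fix $n=\dim V$ and $r=\dim W\geq 1$.

\begin{lemma}
\label{lem:finite}
There is a number $q_0=q_0(n,r)$ such that every $\frac14$-thin quadratic map
$Q:V\to W$ over a finite field $\F_q$ with $q\geq q_0$ has a non-singular zero.
\end{lemma}

\begin{proof}
Implied constants depend only on $n$ and $r$. The rank loci are defined by
equations of degree at most $n$. By B\'ezout's theorem and thinness, there are
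$O(q^{\rho/4})$ elements $\mu\in W^*$ with $\r\kern-0pt{}\relax$%
$\rk A_\mu=\rho$, and only $\mu=0$ has rank $0$. Let $\psi$ be a non-trivial
additive character of $\F_q$. For a subspace $U\subset V$, we have
\begin{equation}
\label{eqn:Gauss}
\#\{x\in U: Q(x)=0\}=q^{-r}\sum_{\mu\in W^*}\sum_{x\in U}\psi(Q_\mu(x)).
\end{equation}
Squaring shows that the inner sum has absolute value at most
$q^{\dim U-\frac12\rk(A_\mu|_U)}$. Taking $U=V$, we see that $Q$ has
$q^{n-r}(1+O(q^{-1/4}))$ zeros.

Now let $U$ be the radical of a form $A_\lambda$ of rank $\rho\geq 1$. Then
$\rk(A_\mu|_U)\geq\rk A_\mu-2\rho$. By (\ref{eqn:Gauss}), the number of zeros in
$U$ is
$$\ll q^{n-\rho-r}\sum_{\rho'=0}^n q^{\rho'/4-\max(0,\,\rho'-2\rho)/2}
\ll q^{n-r-\rho/2}.$$
Summing over $\lambda\neq0$, we find that the number of singular zeros is
$$\ll q^{n-r}\sum_{\rho=1}^n q^{\rho/4-\rho/2}\ll q^{n-r-1/4}.$$
For large $q$, this is less than the number of all zeros.
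\end{proof}

\begin{proposition}
\label{prop:local}
Let $F$ be a finite extension of $\Q_p$ whose residue field has at least
$q_0(n,r)$ elements. Then every $64$-stable quadratic map $Q:V\to W$ over $F$ has
a non-singular zero.
\end{proposition}

\begin{proof}
Let $\mathcal O$ be the valuation ring, $\pi$ a uniformizer, and $v$ the
normalized valuation. Fix lattices $M_0\subset V$ and $N_0\subset W$ with
$Q(M_0)\subset N_0$. For lattices $M\subset M_0$ and $N\subset N_0$ with
$Q(M)\subset N$, put
$$\Phi(M,N)=\length(M_0/M)-16\,\length(N_0/N).$$

We claim that $\Phi$ is bounded below. By the elementary divisor theorem, there
are bases $(e_i)$ of $M_0$ and $(f_j)$ of $N_0^*$, and integers $b_i,a_j\geq 0$,
such that $M$ is spanned by the $\pi^{b_i}e_i$ and $N$ is defined by the
conditions $v(f_j(w))\geq a_j$. Then $\Phi=\sum b_i-16\sum a_j$, and the
inclusion $Q(M)\subset N$ gives
\begin{equation}
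\label{eqn:valuations}
v(c_{jil})+b_i+b_l\geq a_j.
\end{equation}
Suppose that $\Phi\to-\infty$ along a sequence of pairs $(M,N)$. Then
$t=\sum a_j$ tends to infinity, and eventually $\sum b_i\leq 16t$. The groups
$GL_n(\mathcal O)$ and $GL_r(\mathcal O)$ are compact. Passing to a subsequence,
we can therefore assume that the bases converge, and that $a_j/t$ and $b_i/t$
converge to limits $a_j^\infty$ and $b_i^\infty$. If a coefficient $c_{jil}$ is
non-zero in the limit, then its valuation is eventually constant. So, by
(\ref{eqn:valuations}), the limits are admissible weights for the limit bases.
They satisfy $\sum a_j^\infty=1$ and $\sum b_i^\infty\leq 16$, contrary to Lemma
\ref{lem:weights}. This proves the claim.

Choose $(M,N)$ such that $\Phi$ is minimal. Then the reduction
$\bar Q:M/\pi M\to N/\pi N$ is $16$-stable. Indeed, suppose that
$\bar Q_\lambda|_U=0$ for all $\lambda\in\Lambda$. Let $M'\subset M$ and
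$N'\subset N$ be the preimages of $U$ and of $\Lambda^\perp$. Then
$Q(M')\subset N'$, and
$$0\leq\Phi(M',N')-\Phi(M,N)=\codim U-16\dim\Lambda.$$
By Propositions \ref{prop:basechange} and \ref{prop:thin}, the map $\bar Q$ is
$\frac17$-thin. It has a non-singular zero by Lemma \ref{lem:finite}, and this
zero lifts to $F$ by Hensel's lemma.
\end{proof}

\section{Level sets of exponential sums}
\label{sec:level}

In this section, $Q$ is a $\kappa$-thin system of $r\geq 1$ quadratic forms in
$n$ variables with coefficients in $\Z$. For $\lambda\in\R^r$, we regard
$A_\lambda$ as a symmetric matrix. It is integral for $\lambda\in\Z^r$. We write
$|\cdot|$ for the Euclidean norm, and $s_1(A)\geq s_2(A)\geq\cdots$ for the
singular values of a matrix $A$, continued by zeros. Thus, $s_{\rho+1}(A)$ is the
distance, in the operator norm, from $A$ to the matrices of rank at most $\rho$.

Fix a smooth function $w$ on $\R^n$ with compact support. With
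$\ee(t)=e^{2\pi it}$, put
$$S(\lambda)=\sum_{x\in\Z^n}w(x/B)\,\ee(Q_\lambda(x)).$$
Here $B$ is a real parameter, which is always assumed to be sufficiently large.
Implied constants may depend on $Q$, on $w$ and on fixed parameters such as
$\eps$, but not on $B$ or $\lambda$. In exponents, the constant in $O(\eps)$
depends only on $n$, $r$ and $\kappa$.

\subsection{The lattice attached to $\lambda$}
The following construction is due to Davenport \cite[Chapter 12]{Dav05}. For
$\lambda\in\R^r$, equip $\R^n\times\R^n$ with the norm
$$\|(h,y)\|_\lambda=\max\left(|h|,\ B^2|A_\lambda h-y|\right).$$
Let $1\leq m_1\leq\dots\leq m_{2n}$ be the successive minima of $\Z^{2n}$ for
this norm, and put
$$u_i(\lambda)=\min(1,\log_Bm_i),\qquad
\sigma(\lambda)=u_1(\lambda)+\dots+u_n(\lambda).$$
These are continuous functions on $\T^r=\R^r/\Z^r$. For all $\lambda,\lambda'$
and all vectors $(h,y)$, $(h',y')$, we have
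\begin{equation}
\label{eqn:pairing}
h'\cdot y-h\cdot y'=h\cdot A_{\lambda-\lambda'}h'-h'\cdot(A_\lambda h-y)
+h\cdot(A_{\lambda'}h'-y').
\end{equation}
For lattice vectors, the left hand side is an integer. Taking
$\lambda=\lambda'$, we see that the lattice vectors of norm less than $B/2$ span
an isotropic subspace for the standard symplectic form. Hence $m_{n+1}\geq B/2$.

\begin{lemma}
\label{lem:Weyl}
We have $|S(\lambda)|\ll B^{n-\sigma(\lambda)/2}$.
\end{lemma}

\begin{proof}
Expanding the square gives
$$|S(\lambda)|^2\leq\sum_{h\in\Z^n}\Big|\sum_{x\in\Z^n}
w\Big(\frac{x+h}{B}\Big)\overline{w\Big(\frac xB\Big)}\,
\ee(x\cdot A_\lambda h)\Big|.$$
Only vectors with $|h|\ll B$ contribute. Poisson summation in $x$ therefore
yields
$$|S(\lambda)|^2\ll B^n\sum_{(h,y)\in\Z^{2n}}
\left(1+\|(h,y)\|_\lambda/B\right)^{-2n-1}.$$
For $T\geq1$, the number of lattice vectors of norm at most $TB$ is
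$\ll\prod_{i=1}^{2n}(1+TB/m_i)$; see for instance \cite{Hen02}. Since
$m_{n+1}\geq B/2$, this is $\ll T^{2n}B^{n-\sigma(\lambda)}$. Summing over
$T=1,2,4,\dots$ gives $|S(\lambda)|^2\ll B^{2n-\sigma(\lambda)}$.
\end{proof}

\begin{lemma}
\label{lem:short}
Fix $0<\nu<1$ and $\eps>0$. Let $\lambda\in[0,1]^r$, and let
$(h_1,y_1),\dots,(h_d,y_d)$ be linearly independent vectors of $\Z^{2n}$ with
$\|(h_i,y_i)\|_\lambda\leq B^{a_i}$, where $0\leq a_i\leq 1$. Let $H$ be the
matrix with columns $h_i$. Then at most $\nu^{-1}\sum a_i+\eps$ of the numbers
$s_1(H),\dots,s_d(H)$ are less than $B^{-\nu}$.
\end{lemma}

\begin{proof}
Let $G$ be the $2n\times d$ matrix with columns $(h_i,A_\lambda h_i-y_i)$. It is
obtained from an integral matrix of rank $d$ by applying the involution
$(h,y)\mapsto(h,A_\lambda h-y)$, which is bounded uniformly in $\lambda$. Hence
$s_1(G)\cdots s_d(G)\gg 1$. The $i$-th column of $G$ has length at most
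$2B^{a_i}$. Taking exterior powers, we obtain
$s_1(G)\cdots s_l(G)\ll B^{\sum a_i}$ for all $l$. Finally, the lower half of $G$
is $O(B^{-1})$, so that $s_i(G)=s_i(H)+O(B^{-1})$. If $t$ of the numbers $s_i(H)$
are less than $B^{-\nu}$, it follows that $1\ll B^{\sum a_i-\nu t}$.
\end{proof}

\subsection{A covering lemma}
The next lemma is the only place in this section where thinness is used.

\begin{lemma}
\label{lem:cover}
For every $\eps>0$ there is $\tau>0$ with the following property. Let
$0\leq v_0<v_1\leq 2$, and let $\rho:[v_0,v_1]\to\Z_{\geq0}$ be monotone. Let
$E\subset\R^r$ be a set of diameter at most $B^{-v_0}$. Assume that for all
$v\in[v_0,v_1]$ and all $\lambda,\lambda'\in E$ with
$|\lambda-\lambda'|\leq B^{-v}$, we have
$$s_{\rho(v)+1}(A_{\lambda-\lambda'})\leq\tau B^{-v}.$$
Then $E$ is the union of $O(B^{\kappa I+\eps})$ subsets of diameter at most
$B^{-v_1}$, where $I=\int_{v_0}^{v_1}\rho(v)\,dv$.
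\end{lemma}

\begin{proof}
We can assume $\rho(v)\leq n$. For $0\leq l\leq n$, let $Z_l$ be the set of
$\beta\in\R^r$ with $|\beta|\leq1$ and $\rk A_\beta\leq l$. This is a bounded
part of a real algebraic set of dimension at most $\kappa l$. It can therefore
be covered by $O(\delta^{-\kappa l})$ open balls of diameter $\delta$, for all
$0<\delta<1$; see \cite{Won93}. Fix $\delta<1$, independent of $B$, so small that
$\delta^{-\kappa l-\eps/2}$ balls suffice for every $l$. By compactness, there is
$\tau>0$ such that, for every $l$, the same balls cover
$$\{\beta\in\R^r:\ |\beta|\leq1,\ s_{l+1}(A_\beta)\leq\tau\}.$$

Let $E'\subset E$ have diameter at most $B^{-v}$, where $v\in[v_0,v_1]$, and let
$\lambda'\in E'$. Then $B^v(E'-\lambda')$ lies in the displayed set for
$l=\rho(v)$. With $\Delta=\log_B(1/\delta)$, it follows that $E'$ is the union of
at most $B^{(\kappa\rho(v)+\eps/2)\Delta}$ subsets of diameter at most
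$B^{-v-\Delta}$. We apply this successively for $v=v_0,v_0+\Delta,\dots$ until we
pass $v_1$. Since $\rho$ is monotone and bounded by $n$, the sum of the numbers
$(\kappa\rho(v)+\eps/2)\Delta$ is at most $\kappa I+\eps+O(\Delta)$. As
$B^\Delta=1/\delta$ is a constant, the lemma follows.
\end{proof}

\subsection{The level set estimate}

\begin{proposition}
\label{prop:level}
Fix $a_1,\dots,a_n\in[0,1]$, put $\sigma=\sum a_i$, and let
$$E=\{\lambda\in[0,1]^r:\ u_i(\lambda)\leq a_i\text{ for }i=1,\dots,n\}.$$
Then for every $\eps>0$ we have
$$\vol(E)\ll B^{-2r+22\kappa\sigma+\eps}.$$
\end{proposition}

\begin{proof}
It suffices to prove this for $\eps<1/20$, and with $O(\eps)$ in place of $\eps$
in the exponent. For each $\lambda\in E$, choose linearly independent vectors
$(h_i,y_i)\in\Z^{2n}$ realizing $m_1,\dots,m_n$. If $a_i<1$, then
$\|(h_i,y_i)\|_\lambda\leq B^{a_i}$.
\vspace{1ex}

\noindent
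\emph{Step 1. The set $E$ is the union of $O(B^{18\kappa\sigma+O(\eps)})$ subsets
of diameter at most $B^{-1-\eps}$.}

First cut $E$ into $O(B^{r\eps})$ subsets of diameter at most $B^{-\eps}$. We
will apply Lemma \ref{lem:cover} to each of them, on the interval
$[\eps,1+\eps]$, with
$$\rho(v)=2\left(\#\{i: a_i>v/4\}+\lfloor 5\sigma+\eps\rfloor\right).$$
The integral of this function is at most $2(4\sigma+5\sigma)+O(\eps)$. So, we
only need to verify the hypothesis of the lemma.

Let $\lambda,\lambda'\in E$, and assume that $\beta=\lambda-\lambda'$ satisfies
$|\beta|\leq B^{-v}$. Let $(h_i,y_i)$ and $(h_i',y_i')$ be the vectors chosen for
$\lambda$ and $\lambda'$, and let $J=\{i: a_i\leq v/4\}$. Let $i,l\in J$, and
apply (\ref{eqn:pairing}) to $(h_i,y_i)$ and $(h'_l,y'_l)$. The first term on the
right is $O(B^{-v/2})$, and the other two are $O(B^{v/2-2})$. Since $v\geq\eps$,
the integer on the left vanishes. Therefore,
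\begin{equation}
\label{eqn:small}
|h_i\cdot A_\beta h'_l|\ll B^{v/2-2}\qquad(i,l\in J).
\end{equation}
Let $H$ be the matrix with columns $h_i$, $i\in J$. Let $U\subset\R^n$ be the
span of its left singular vectors with singular value at least $B^{-1/5}$. By
Lemma \ref{lem:short} with $\nu=1/5$, we have $\codim U\leq\rho(v)/2$. Every
unit vector in $U$ is of the form $Hz$ with $|z|\leq B^{1/5}$. Define $U'$ in the
same way for $\lambda'$. By (\ref{eqn:small}), the bilinear form $A_\beta$ has
norm $O(B^{2/5+v/2-2})$ on $U\times U'$. Hence
$$s_{\rho(v)+1}(A_\beta)\ll B^{v/2-8/5}\leq B^{-v-1/40},$$
where we used $v\leq 21/20$. This verifies the hypothesis for large $B$.
\vspace{1ex}

\noindent
\emph{Step 2. If $\lambda,\lambda_0\in E$ and if $\beta=\lambda-\lambda_0$
satisfies $|\beta|\leq B^{-1-\eps}$, then}
\begin{equation}
\label{eqn:repulsion}
\prod_{i=1}^n\max\left(1,B^2s_i(A_\beta)\right)\ll B^{2\sigma}.
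\end{equation}

Let $X_\lambda$ be the set of $h\in\Z^n$ such that $|h|\leq B$ and such that
$A_\lambda h$ is within $1/B$ of $\Z^n$. Consider the integral combinations
$\sum t_i(h_i,y_i)$ over the indices with $a_i<1$, where
$|t_i|\leq B^{1-a_i}/n$. They are distinct, and they have norm at most $B$. A
lattice vector $(h,y)$ of norm at most $B$ is determined by $h$. Hence
$\#X_\lambda\gg B^{n-\sigma}$, and the same holds for $\lambda_0$.

The map $X_\lambda\times X_{\lambda_0}\to\Z^n$, $(h,h_0)\mapsto h-h_0$, takes
$O(B^n)$ values. So, it has a fibre with $\gg B^{n-2\sigma}$ elements. The
difference of two elements of this fibre has the form $(z,z)$. We thus obtain
$\gg B^{n-2\sigma}$ vectors $z\in\Z^n$ with $|z|\leq2B$ for which both
$A_\lambda z$ and $A_{\lambda_0}z$ are within $2/B$ of $\Z^n$. Then $A_\beta z$
is within $4/B$ of $\Z^n$. Since $|A_\beta z|\ll B^{-\eps}$, this means that
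$|A_\beta z|\leq 4/B$.

With respect to an orthonormal eigenbasis of $A_\beta$, all these vectors $z$ lie
in a box with sides $O(L_i)$, where $L_i=B/\max(1,B^2s_i(A_\beta))$. We have
$L_i\geq1$ because $s_i(A_\beta)\ll B^{-1-\eps}$. The box therefore contains
$O(\prod L_i)$ points of $\Z^n$. Hence $B^{n-2\sigma}\ll\prod L_i$, which is
(\ref{eqn:repulsion}).
\vspace{1ex}

\noindent
\emph{Step 3. A subset $E'\subset E$ of diameter at most $B^{-1-\eps}$ is the
union of $O(B^{4\kappa\sigma+O(\eps)})$ subsets of diameter at most
$B^{-2+\eps}$.}

Fix $\lambda_0\in E'$. For $\lambda\in E'$, let $b_i$ be the smallest
non-negative multiple of $\eps$ such that
$s_i(A_{\lambda-\lambda_0})\leq B^{b_i-2}$. By Step 2, we have
$\sum b_i\leq2\sigma+O(\eps)$. There are $O(1)$ possibilities for
$(b_1,\dots,b_n)$, so we can assume this tuple to be constant on $E'$. For
$v\in[1+\eps,2-\eps]$, put
$$\rho(v)=2\,\#\{i: b_i>2-\eps-v\}.$$
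For $\lambda\in E'$, at most $\rho(v)/2$ singular values of
$A_{\lambda-\lambda_0}$ exceed $B^{-v-\eps}$. It follows that
$s_{\rho(v)+1}(A_{\lambda-\lambda'})\leq 2B^{-v-\eps}$ for all
$\lambda,\lambda'\in E'$. The integral of $\rho$ is at most
$2\sum b_i\leq4\sigma+O(\eps)$. Now apply Lemma \ref{lem:cover}.
\vspace{1ex}

By Steps 1 and 3, the set $E$ is covered by $O(B^{22\kappa\sigma+O(\eps)})$ balls
of volume $O(B^{-2r+r\eps})$. This finishes the proof.
\end{proof}

\section{The Hasse principle for thin systems}
\label{sec:Hasse}

We keep the notation of Section \ref{sec:level}, and we now take
$\kappa=\frac1{63}$. Note that $\frac12-22\kappa>\frac17$. For $R\geq1$, let
$$D(R)=\{(\alpha,\gamma)\in(\Q/\Z)^r\times\R^r:\
\alpha\text{ has order}\leq R,\ |\gamma|\leq R\}.$$
The set of major arcs $\fM(R)\subset\T^r$ consists of the points
$\alpha+B^{-2}\gamma$ with $(\alpha,\gamma)\in D(R)$.

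\begin{lemma}
\label{lem:minor}
For fixed $0<\theta<1$, we have
$$\int_{\T^r\setminus\fM(B^\theta)}|S(\lambda)|\,d\lambda\ll B^{n-2r-\theta/32}.$$
\end{lemma}

\begin{proof}
Put $\eta=\theta/4$. We first show that a point $\lambda\in[0,1]^r$ with
$\sigma(\lambda)<\eta$ lies in $\fM(B^\theta)$. Choose linearly independent
vectors $(h_i,y_i)$ realizing $m_1,\dots,m_n$. Their norms are
$B^{u_i(\lambda)}$. Let $H$ and $Y$ be the square matrices with columns $h_i$
and $y_i$. By Lemma \ref{lem:short} with $\nu=2\eta$ and $\eps=1/4$, all singular
values of $H$ are at least $B^{-2\eta}$. By Hadamard's inequality,
$|\det H|\leq B^\eta$. Since $A_\lambda H-Y=O(B^{\eta-2})$, we obtain
$$A_\lambda=YH^{-1}+O(B^{3\eta-2}).$$
The injective map $\lambda\mapsto A_\lambda$ has a linear left inverse defined
over $\Q$. Applying it, we see that $\lambda$ is within $O(B^{3\eta-2})$ of a
rational point with denominator $O(B^\eta)$. Hence $\lambda\in\fM(B^{4\eta})$.

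It remains to integrate over the set where $\sigma(\lambda)\geq\eta$. Let $\eps$
be the reciprocal of a large integer. Round each $u_i(\lambda)$ up to a multiple
$a_i$ of $\eps$. This divides the set into $O(1)$ parts. On each part, the number
$\sigma=\sum a_i$ satisfies $\sigma\geq\eta$ and
$\sigma(\lambda)\geq\sigma-n\eps$. By Lemma \ref{lem:Weyl} and Proposition
\ref{prop:level}, the integral of $|S|$ over this part is
$$\ll B^{n-\sigma/2+n\eps/2}\,B^{-2r+22\kappa\sigma+\eps}
\leq B^{n-2r-\eta/7+(n/2+1)\eps}.$$
For small $\eps$, the last expression is at most $B^{n-2r-\eta/8}$.
\end{proof}

\begin{theorem}
\label{thm:Hasse}
Let $k$ be a number field, and let $Q:V\to W\neq0$ be a $\frac1{63}$-thin
quadratic map over $k$. If $Q$ has a non-singular zero over every completion of
$k$, then $Q$ has a non-trivial zero over $k$.
\end{theorem}

\begin{proof}
Regard $Q$ as a quadratic map of $\Q$-vector spaces. Over $\bar\Q$, it becomes
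the direct sum of the conjugates of $Q$. Rank is additive in direct sums, so each
rank locus is a finite union of products of rank loci of the conjugates. The new
map is therefore $\frac1{63}$-thin. It has non-singular zeros over $\R$ and over
all $\Q_p$. Thus, we can assume that $k=\Q$ and that $Q$ has integral
coefficients.

Let $x_0$ be a non-singular real zero. Choose $w\geq0$ with $w(x_0)>0$ such that
$Q$ is a submersion on the support of $w$. In particular, $w(0)=0$. It suffices
to show that
$$N(B)=\sum_{x\in\Z^n,\ Q(x)=0}w(x/B)=\int_{\T^r}S(\lambda)\,d\lambda$$
is positive for large $B$. For $\alpha\in(\Q/\Z)^r$ of order $q$ and for
$\gamma\in\R^r$, put
$$S_\alpha=q^{-n}\sum_{x\in(\Z/q)^n}\ee(Q_\alpha(x)),\qquad
I(\gamma)=\int_{\R^n}w(x)\,\ee(Q_\gamma(x))\,dx.$$
Let $\theta=1/(2r+4)$ and $R=B^\theta$. The map $D(R)\to\fM(R)$ is a bijection,
and $\fM(R)$ has volume $O(R^{2r+1}B^{-2r})$. Split the sum defining $S$ into
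residue classes modulo $q$, and compare each part with an integral. For
$(\alpha,\gamma)\in D(R)$, this gives
\begin{equation}
\label{eqn:major}
S(\alpha+B^{-2}\gamma)=B^nS_\alpha I(\gamma)+O(B^{n-1}R^2).
\end{equation}
The integral of the error term over $\fM(R)$ is $O(B^{n-2r}R^{-1})$.

We integrate over $D(R)$ with respect to the product of counting measure and
Lebesgue measure. By (\ref{eqn:major}), and by Lemma \ref{lem:minor} applied with
$\theta/2$, we have
$$\int_{D(R)\setminus D(R^{1/2})}|S_\alpha I(\gamma)|\ll R^{-1/64}.$$
This statement no longer involves $B$, and it holds for all large $R$. Summing it
over $R=2^{2^j}$, we see that $\sum_\alpha\int|S_\alpha I(\gamma)|\,d\gamma$ is
finite. Since $S_0=1$ and $I(0)>0$, both
$$\mathfrak S=\sum_\alpha S_\alpha\qquad\text{and}\qquad
\mathfrak I=\int_{\R^r}I(\gamma)\,d\gamma$$
converge absolutely. From (\ref{eqn:major}) and Lemma \ref{lem:minor} we now
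obtain
$$N(B)=\left(\mathfrak S\,\mathfrak I+o(1)\right)B^{n-2r}.$$

We have $S_{\alpha+\alpha'}=S_\alpha S_{\alpha'}$ if $\alpha$ and $\alpha'$ have
coprime orders. So, $\mathfrak S$ is the absolutely convergent product over all
primes $p$ of the limits
$$\lim_{j\to\infty}p^{j(r-n)}\,\#\{x\in(\Z/p^j)^n: Q(x)=0\}.$$
These are positive by Hensel's lemma, since $Q$ has a non-singular zero in
$\Z_p^n$. Hence $\mathfrak S>0$. By the choice of $w$, the push-forward of
$w(x)\,dx$ along $Q$ has a smooth, compactly supported density $\phi$ with
$\phi(0)>0$. Its Fourier transform is $I$, and thus $\mathfrak I=\phi(0)>0$.
\end{proof}

\section{The $u$-invariant and Grothendieck-Witt theory}
\label{sec:u}

\subsection{Systems over number fields}

\begin{theorem}
\label{thm:systems}
Let $k$ be a totally imaginary number field. Consider a system of $r$ quadratic
forms over $k$ in more than $128r$ variables. Then for every sufficiently large
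prime $f$, the system has a non-trivial zero in an extension of $k$ of degree
$f$. In particular, it has one in an extension of odd degree.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:regularize}, we can replace the system with a $128$-stable map
$Q:V\to W$ such that $V\neq0$. If $W=0$, there is nothing to prove. Otherwise,
let $q_0=q_0(\dim V,\dim W)$ be as in Lemma \ref{lem:finite}. By Propositions
\ref{prop:basechange} and \ref{prop:thin}, the map $Q$ is $64$-stable over every
extension of $k$, and it is $\frac1{63}$-thin.

Let $f>[k:\Q]$ be a prime with $2^f\geq q_0$. By the Chinese remainder theorem,
there is a monic polynomial $g\in\Z[t]$ of degree $f$ which is irreducible modulo
$2$ and modulo every prime $p<q_0$. As $f$ is prime to $[k:\Q]$, the ring
$L=k[t]/(g)$ is a field. A residue field of $L$ of characteristic $p<q_0$
contains a root of $g$, and hence has at least $p^f$ elements. So, all residue
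fields of $L$ have at least $q_0$ elements.

By Proposition \ref{prop:local}, the map $Q$ has a non-singular zero over every
non-archimedean completion of $L$. In particular, the scheme of non-singular
zeros is non-empty. It therefore has points over the archimedean completions,
which are all complex. Now apply Theorem \ref{thm:Hasse} over $L$.
\end{proof}

\subsection{Finitely generated fields}

\begin{theorem}
\label{thm:u}
Let $K$ be a field of transcendence degree $m$ over a totally imaginary number
field. Then $r$ quadratic forms over $K$ in more than $2^{m+7}r$ variables have a
non-trivial common zero in an extension of $K$ of odd degree. In particular,
$$u(K)\leq2^{m+7}.$$
\end{theorem}

\begin{proof}
We follow \cite{Lan52} and \cite{Lee13}. An \'etale algebra of odd degree over a
field has a factor of odd degree. We can therefore replace $K$ with a subfield
containing the coefficients and the given number field, and assume that $K$ is
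finitely generated. Let $k$ be the algebraic closure of $\Q$ in $K$. This is a
totally imaginary number field. Let $k'\subset\bar k$ be the fixed field of a
Sylow $2$-subgroup of the absolute Galois group of $k$.

Say that a field has property $T(c)$ if, for all $r$, every system of $r$
quadratic forms over it in more than $cr$ variables has a non-trivial zero. The
field $k'$ has property $T(128)$. Indeed, a system over $k'$ is defined over a
number field $k_1$ with $k\subset k_1\subset k'$. By Theorem \ref{thm:systems},
it has a non-trivial zero in an extension $L/k_1$ of odd degree. Some factor of
$L\otimes_{k_1}k'$ has odd degree over $k'$, and hence is equal to $k'$.

Property $T(c)$ passes to finite extensions, by restriction of scalars. If $F$
has property $T(c)$, then $F(t)$ has property $T(2c)$. To see this, consider $r$
forms in $n>2cr$ variables whose coefficients are polynomials of degree at most
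$e$. Substitute polynomials of degree at most $D$ for the variables. This yields
$r(2D+e+1)$ quadratic forms over $F$ in $n(D+1)$ variables, and we have
$n(D+1)>cr(2D+e+1)$ for large $D$.

Since $k$ is algebraically closed in $K$, the ring $K\otimes_kk'$ is a field. It
is finite over $k'(t_1,\dots,t_m)$, and so it has property $T(2^{m+7})$. It is
also a union of extensions of $K$ of odd degree. This proves the first claim. The
second follows from Springer's theorem, by which an anisotropic form remains
anisotropic in an extension of odd degree \cite[Corollary 18.5]{EKM08}.
\end{proof}

\begin{remark}
If $K$ is finitely generated in Theorem \ref{thm:u}, then $u(K)\geq2^{m+2}$. This
is because number fields have anisotropic forms of dimension $4$, and because the
$u$-invariant of a discretely valued field is at least twice that of its residue
field when the latter has characteristic $0$.
\end{remark}

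For a real field, one defines $u(K)$, following Elman and Lam, as the supremum of
the dimensions of the anisotropic forms whose Witt class is torsion. For non-real
fields, this agrees with the previous definition.

\begin{corollary}
\label{cor:fg}
For every field $K$ of transcendence degree $m$ over $\Q$, we have
$u(K)\leq2^{m+9}$. In particular, all finitely generated fields have finite
$u$-invariant.
\end{corollary}

\begin{proof}
We have $u(K)\leq4u(K(\sqrt{-1}))$ by \cite[Theorem 37.4]{EKM08}, and Theorem
\ref{thm:u} applies to $K(\sqrt{-1})$. Finitely generated fields of positive
characteristic are covered by \cite{Lan52}.
\end{proof}

\begin{corollary}
\label{cor:perind}
Let $K$ be a field of transcendence degree $m$ over $\Q$, and let $\alpha$ be a
Brauer class over $K$ whose period is a power of $2$. Then $\ind(\alpha)$ divides
$\per(\alpha)^{2^{m+6}}$.
\end{corollary}

\begin{proof}
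Put $d=2^{m+6}$, and assume first that $\sqrt{-1}\in K$. By Merkurjev's theorem
\cite[Chapter VIII]{EKM08}, a class of period $2$ is the Clifford invariant of an
anisotropic form in $I^2(K)$. By Theorem \ref{thm:u}, this form has dimension at
most $2d$, so the index of the class divides $2^{d-1}$. The same holds over all
finite extensions of $K$. If $\alpha$ has period $2^e$, we split $2^{e-1}\alpha$
by an extension of degree dividing $2^{d-1}$, and we find by induction that
$\ind(\alpha)$ divides $2^{e(d-1)}$. For general $K$ and $e\geq1$, adjoining
$\sqrt{-1}$ shows that $\ind(\alpha)$ divides $2^{e(d-1)+1}$, which divides
$2^{ed}$.
\end{proof}

\subsection{Orthogonal groups and the Grothendieck-Witt space}
Let $GW(K)$ be the Grothendieck-Witt spectrum of \cite{Sch17}, and let
$\Omega^\infty_0GW(K)$ be the connected component of $0$ in its infinite loop
space. In the following statement, orthogonal groups are considered as discrete
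groups.

\begin{corollary}
\label{cor:GW}
Let $K$ be a field of transcendence degree $m$ over a totally imaginary number
field. For every non-degenerate quadratic form $q$ over $K$ with
$\dim q\geq2^{m+7}+4i+8$, the natural map is an isomorphism
$$H_i(O(q),\Z)\stackrel{\cong}{\longrightarrow}H_i(\Omega^\infty_0GW(K),\Z).$$
\end{corollary}

\begin{proof}
Let $\mathbb H$ denote the hyperbolic plane. By Friedrich's stability theorem
\cite{Fri17}, the map $H_i(O(q),\Z)\to H_i(O(q\perp\mathbb H),\Z)$ is bijective
whenever the Witt index of $q$ is at least $2i+2+\operatorname{usr}(K)$. Here
$\operatorname{usr}(K)\leq2$ is the unitary stable rank. By Theorem \ref{thm:u},
the Witt index of $q$ is at least $2i+4$. Hence $H_i(O(q),\Z)$ is the colimit of
the groups $H_i(O(q\perp\mathbb H^j),\Z)$ as $j\to\infty$. By
\cite[Theorem A.1]{Sch17}, the space $\Omega^\infty GW(K)$ is the group
completion of the classifying space of the groupoid of non-degenerate forms.
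Since every form is an orthogonal summand of a hyperbolic form, the colimit is
$H_i(\Omega^\infty_0GW(K),\Z)$.
\end{proof}

\end{document}
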